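\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bA}{\mathbf A}
\newcommand{\bx}{\mathbf x}
\newcommand{\mm}{\mathfrak m}

\begin{document}

\title{Gaps between totients and the range of the iterated Euler function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
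We prove that for all large $x$ there is a totient between $x$ and $x+x^{5/12}$; in fact any exponent greater than $17/41$ will do. This answers a question of Ford, and the intervals are shorter than those in which the Riemann Hypothesis is known to give primes. The proof rests on a structural fact: there is a number $d\le\exp\{(\log x)^\eps\}$, almost all of whose multiples up to $x$ are totients. We also prove the conjecture of Erd\H os and Hall that, for each fixed $k$, the $k$th iterate of Euler's function takes $x/(\log x)^{k+o(1)}$ values up to $x$.
\end{abstract}

\maketitle

\section{Introduction}

A totient is a value of Euler's function $\phi$. Write $\phi_k$ for the $k$-fold composition of $\phi$, and put
\begin{align*}
V(x)&=|\{v\le x: v=\phi(n)\text{ for some }n\}|,\\
V^{(k)}(x)&=|\{v\le x: v=\phi_k(n)\text{ for some }n\}|.
\end{align*}
The size of $V(x)$ is now well understood. Erd\H os \cite{E} proved that $V(x)=x/(\log x)^{1+o(1)}$, Ford \cite{F} found the order of magnitude, and an asymptotic formula appears in the recent preprint \cite{O1}. We take up three problems which these results leave open.

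\medskip
1. How far apart can consecutive totients be?

2. How dense can the totients be in an arithmetic progression?

3. How large is $V^{(k)}(x)$?

\subsection{Gaps between totients}
Because $\phi(p)=p-1$, every theorem on primes in short intervals yields one on totients. Baker, Harman and Pintz \cite{BHP} reach intervals of length $x^{0.525}$, and Ford \cite[Theorem 4]{F} found the order of the number of totients in such intervals. The Riemann Hypothesis gives length $O(x^{1/2}\log x)$. Ford \cite[\S1.2]{F} asked whether an interval of length $x^{1/2}$ starting at $x$ must contain a totient once $x$ is large. The best result so far is that of Ascott and Ter\"av\"ainen \cite{AT}, who solved a problem of Shparlinski by obtaining length $x^{1/2}(\log x)^C$ unconditionally. We answer Ford's question with a power of $x$ to spare.

\begin{thm}\label{gaps}
Let $\theta>17/41=0.41463\ldots$ and $\eps>0$. If $x$ is sufficiently large and $x^\theta\le h\le x$, then
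\[
V(x+h)-V(x)\ge h\exp\{-(\log x)^\eps\}.
\]
In particular, $(x,x+x^{5/12}]$ contains a totient for every large $x$.
\end{thm}

\subsection{Progressions consisting mostly of totients}
The totients are only slightly more numerous than the primes, but they are distributed very differently. The Brun--Titchmarsh inequality prevents the primes up to $x$ from filling a positive proportion of any progression of modulus $x^{o(1)}$. The totients fill such a progression almost completely.

\begin{thm}\label{multiples}
Fix $A,\eps>0$. For every large $x$ there is an integer $d\le\exp\{(\log x)^\eps\}$ such that all but $O\big(x/(d(\log x)^A)\big)$ of the multiples of $d$ in $[1,x]$ are totients.
\end{thm}

It follows that for every $A$ and all large $x$, the totients up to $x$ contain an arithmetic progression with more than $(\log x)^A$ terms.

\subsection{The conjecture of Erd\H os and Hall}
In 1977, Erd\H os and Hall \cite{EH} suggested that $V^{(k)}(x)=x/(\log x)^{k+o(1)}$ for every fixed $k$, and they proved the upper bound for $k=2$. Luca and Pomerance \cite{LP} proved the upper bound for all $k$ and the lower bound for $k=2$. For $k\ge3$ the lower bound was, to our knowledge, available only under a quantitative Prime $k$-tuples Conjecture.

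\begin{thm}\label{iterates}
For every fixed $k\ge1$ we have $V^{(k)}(x)=x/(\log x)^{k+o(1)}$ as $x\to\infty$.
\end{thm}

\subsection{Heuristic arguments}
If products of shifted primes are counted by Dirichlet polynomials, as in \cite{AT}, even square-root cancellation only reaches intervals of length about $x^{1/2}$. We count products of unrestricted integers instead. We shall find a small number $d_0$ such that, for almost every $m$, some divisor $a$ of $d_0$ makes $am+1$ prime. The unused part of $d_0$ does no harm, since $\phi(d_0t)=t\phi(d_0)$ when $t$ divides a power of $d_0$. Thus $d_0^3\phi(d_0)m_1m_2m_3$ is a totient for typical $m_1,m_2,m_3$.

Exponential sums produce many products $m_1m_2m_3$ in an interval of length $x^{17/41+\eps}$, with every factor smaller than that length. A thin set of atypical factors then spoils only a small share of the products. Varying a divisor $a$ of a fixed number to make $am+1$ prime is an idea of Prachar \cite{Pr}, developed in \cite{AGP}. The identity for $\phi(d_0t)$ is used to recognize totients in \cite{FLP}.

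The main task is to show that $am+1$ is prime about as often as expected for almost all $m$, when $a$ ranges over a suitable set of numbers of size $m^{o(1)}$ (Proposition \ref{primes}). Here we build on the work of OpenAI on shifted primes \cite{O2,O3}, which has antecedents in \cite{Ta,HeR,Pi}. From \cite{O3} we take the reduction of a bilinear sum to a determinant equation, the insertion of a common factor into two lattice vectors, the description of divisibility by random projective lines, and the removal of a major arc term.

The bilinear estimate of \cite{O3} concerns other coefficients and weights than ours, so we prove what we need directly, and no result of \cite{O2,O3} is assumed. The new point in our proof is that only one large prime factor of $a$ is treated as random. Small prime factors of $a$ make the degrees of the relevant graph much larger than the logarithm of the size of its local pieces. The matrix Chernoff inequality can then replace the analysis of closed walks.

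Section 2 collects the tools. Section 3 treats the determinant equation, and Section 4 deduces the result on primes. Theorems \ref{gaps} and \ref{multiples} are proved in Section 5, and Theorem \ref{iterates} in Section 6.

\section{Preliminary lemmata}

Throughout, $x$ is large and $L=\log x$. We write $n\sim N$ for $N<n\le2N$, and $e(t)=e^{2\pi it}$. The letters $p,q$ denote primes. The functions $\mu,\Lambda,\tau,\tau_i,\omega,\Omega$ have their usual meanings, and $\|\cdot\|$ is the Euclidean norm or the operator norm.

Fix $0<\eta\le1/10$ and an integer $K\ge2$. Let $\cS$ be the set of primes in $(L^\eta,2L^\eta]$, and let $r=|\cS|$. For $0\le j\le K$, let $\cB_j$ be the set of products of $j$ distinct primes of $\cS$, and put $B_j=L^{\eta j}$. Thus $\cB_j\subset[B_j,2^jB_j]$ and $B_jL^{-o(1)}\le|\cB_j|\le B_j$. Let $P$ be any number with
\begin{equation}\label{P}
L^{2\eta}\le\log P\le2L^{2\eta}.
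\end{equation}
Implied constants may depend on $\eta$, $K$ and any other fixed quantities. They are not all effective.

We begin with five known estimates.

\begin{lem}\label{known}
{\rm(a)} For fixed $i,j\ge1$ and $\eps>0$, and for $y^\eps\le h\le y$ and $s\le h^{1/2}$,
\[
\sum_{y<n\le y+h,\ n\equiv1\,(s)}\tau_i(n)^j\ll\frac hs(\log y)^{i^j-1}.
\]

{\rm(b)} Take a fixed number $j$ of pairwise non-proportional forms $a_im+b_i$, with integers $1\le a_i\le x$ and $0\le b_i\le x$. If $x^{1/10}\le M\le x^2$, the forms are simultaneously prime for $O(M(\log L)^jL^{-j})$ integers $m\sim M$.

{\rm(c)} Fix $C$. If $x^{1/100}\le U\le x^3$, $I\subset(U,2U]$ is an interval, $s\le L^C$ and $|t|\le x^4$, then for every $u_0$,
\[
\sum_{u\in I,\ u\equiv u_0\,(s)}\mu(u)u^{it}\ll UL^{-C}.
\]

{\rm(d)} If $x^{1/100}\le V\le x^3$, $|\beta_v|\le1$, and $\cT\subset[-x^4,x^4]$ is covered by $x^{o(1)}$ unit intervals, then $\int_\cT|\sum_{v\sim V}\beta_vv^{it}|^2dt\ll V^2L$.

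{\rm(e)} Put $D_f(s)=\max_{(l,s)=1}|\sum_{n\equiv l\,(s)}f(n)-\phi(s)^{-1}\sum_{(n,s)=1}f(n)|$. Let $\alpha$ and $\beta$ be supported on $[1,M]$ and $[1,N]$. If $0<\Delta\le1$ and $D_\beta(s)\le\|\beta\|N^{1/2}\Delta^9$ for all $s$, then
\[
\sum_{s\le S}D_{\alpha*\beta}(s)\ll\|\alpha\|\|\beta\|\big(\Delta\sqrt{MN}+\sqrt M+\sqrt N+S\big)(\log S)^2.
\]
\end{lem}

\begin{proof}
Part (a) is a case of Shiu's theorem \cite{Sh}, part (b) is the upper bound sieve \cite{HRi}, and part (e) is \cite[Theorem 17.4]{IK}. Part (c) is the standard consequence of Siegel's theorem and the Vinogradov--Korobov zero-free region for Dirichlet $L$-functions. Part (d) follows from the Hal\'asz--Montgomery duality argument \cite[Ch.~9]{IK} and van der Corput's bound $\sum_{v\sim V}v^{it}\ll V/(1+|t|)+V^{1-c}$, which holds for $|t|\le2x^4$ with some $c>0$.
\end{proof}

\begin{lem}\label{equi}
For $\xi>0$, let $\Gamma$ be the set of integer quadruples with $c_1,c_2\ge1$, $c_1d_2-c_2d_1=1$ and $0\le d_1\le\xi c_1$. Let $I_1,I_2\subset[1,Q]$ be intervals, and let $\gcd(l_1,l_2,s)=1$. The number of elements of $\Gamma$ with $c_i\in I_i$ and $c_i\equiv l_i\pmod s$ for $i=1,2$ is
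\[
\frac{\xi|I_1||I_2|}{s^2}\prod_{p\nmid s}\Big(1-\frac1{p^2}\Big)+O\big((1+\xi)Q^{8/5}\big).
\]
\end{lem}

\begin{proof}
For coprime $c_1,c_2$ we need $d_1\equiv-\overline{c_2}\pmod{c_1}$. By orthogonality, the number of such $d_1$ is
\[
\xi+O(1/c_1)+\sum_{0<|h|\le c_1/2}\rho_h\,e(h\overline{c_2}/c_1),
\]
where $\rho_h\ll1/|h|$ does not depend on $c_2$. Sum over $c_2$, detecting the congruence modulo $s$ with additive characters. By completion and Weil's bound, the sum of $e(h\overline{c_2}/c_1)$ is $O((Q/c_1)c_1^{1/2+\eps}(h,c_1)^{1/2})$. The terms other than $\xi$ therefore total $O(Q^{8/5})$. M\"obius inversion counts the coprime pairs $(c_1,c_2)$ with the stated density and an error $O(Q\log 2Q)$.
\end{proof}

The next lemma is a block form of known bounds for random submatrices; compare \cite{RV}. We write $\bA[\cU,\cU']$ for the submatrix of $\bA$ with rows $\cU$ and columns $\cU'$. A dot stands for all rows or all columns.

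\begin{lem}\label{random}
Partition the rows of a matrix $\bA$ into classes, and likewise its columns. Attach to each class a nonempty list of its subsets, so that each member of the class lies in a proportion at most $\delta$ of the listed sets. Suppose there are at most $n$ rows, $n$ columns and $n$ listed sets. Suppose also that
\[
\|\bA[\cU,\cdot]\|^2\le\Delta,\qquad\|\bA[\cdot,\cU']\|^2\le\Delta,\qquad\|\bA[\cU,\cU']\|\le2
\]
for every listed set $\cU$ of rows and $\cU'$ of columns. Choose one set from each list, uniformly and independently, and let $\widetilde\bA$ be the submatrix on the chosen rows and columns. Then for $\kappa\ge1$, with probability at least $1-3n^2e^{-\kappa}$,
\[
\|\widetilde\bA\|\ll\delta\|\bA\|+\sqrt{\kappa\delta\Delta}+\kappa.
\]
\end{lem}

\begin{proof}
Let $X_i$ be independent positive semidefinite matrices of order at most $n$, with $\|X_i\|\le\rho$ and $\|\sum\EE X_i\|\le\sigma$. The matrix Chernoff inequality \cite[Theorem 1.1]{Tr} gives $\PP(\|\sum X_i\|\ge t)\le n(e\sigma/t)^{t/\rho}$ for $t\ge e\sigma$. At $t=e^2\sigma+\kappa\rho$ this is at most $ne^{-\kappa}$.

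Let $\mathcal C$ be the set of chosen columns, and let $\mathbf N$ be any matrix with the same column set as $\bA$. Then $\mathbf N[\cdot,\mathcal C]\mathbf N[\cdot,\mathcal C]^*$ is a sum of independent terms, one for each class, and its mean is at most $\delta\mathbf N\mathbf N^*$. So, except with probability $ne^{-\kappa}$,
\[
\|\mathbf N[\cdot,\mathcal C]\|^2\le e^2\delta\|\mathbf N\|^2+\kappa\max_{\cU'}\|\mathbf N[\cdot,\cU']\|^2.
\]
Taking $\mathbf N=\bA$ and $\mathbf N=\bA[\cU,\cdot]$ gives $\|\bA[\cdot,\mathcal C]\|^2\ll\delta\|\bA\|^2+\kappa\Delta$ and $\|\bA[\cU,\mathcal C]\|^2\ll\delta\Delta+\kappa$ for all $\cU$. Now condition on $\mathcal C$ and apply the same inequality to the rows of $\bA[\cdot,\mathcal C]$.
\end{proof}

\section{The determinant equation}

In this section $1\le j\le K$ and $B=B_j$. Let $\cR\subset\cB_j^2$ be any set of coprime pairs, and let $\cQ_1,\cQ_2$ be disjoint sets of primes in $(P,2P]$. Suppose that
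\begin{equation}\label{UV}
U,V\ge x^{1/100},\qquad X=UV\le x^3.
\end{equation}
Let $\alpha,\alpha'$ be supported on $(U,2U]$ and $\beta,\beta'$ on $(V,2V]$, all bounded by $1$. For a function $F$ on $\ZZ$, put
\[
\Sigma(F)=\sum_{(a,b)\in\cR}\ \sum_{\substack{q\in\cQ_1\\p\in\cQ_2}}\ \sum_{u,v,u',v'}\alpha_u\beta_v\alpha'_{u'}\beta'_{v'}\,F\big(bq(uv-1)-ap(u'v'-1)\big).
\]
Our object is $\Sigma(1_0)$, where $1_0$ is the indicator function of $\{0\}$. Its trivial size is about $XPB$. Set $R=B^3$ and $H=\lfloor BP/R^2\rfloor$, and define the major arc kernel
\[
\mm(t)=\frac1H\max\Big(0,1-\frac{|t|}H\Big)\sum_{s\le R}\ \sum_{\substack{l\bmod s\\(l,s)=1}}e(lt/s).
\]
Note that $|\mm(t)|\le R^2/H=P^{-1+o(1)}$.

\begin{prop}\label{minor}
We have $\Sigma(1_0-\mm)\ll XPB^{1/2}L$.
\end{prop}

\begin{prop}\label{major}
Suppose $\alpha_u=\mu(u)\chi(u)$ on a subinterval of $(U,2U]$ and $\alpha_u=0$ elsewhere, where $\chi$ is a Dirichlet character of modulus $L^{O(1)}$. Then $\Sigma(\mm)\ll XP$.
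\end{prop}

\begin{proof}[Proof of Proposition \ref{minor}]
Put $F=1_0-\mm$. By symmetry we may assume $U\le V$.

\medskip
\emph{Step 1: passage to lattice vectors.}
Let $\cG^*$ be the set of products of exactly $r$ primes of $\cS$, repetitions allowed. Then
\[
|\cG^*\cB_j|\le\binom{2r+j-1}{r-1}\le2^j\binom{2r-1}{r-1}=2^j|\cG^*|.
\]
Split $\cG^*$ into dyadic pieces $\cG$. An integer lies in at most $j+2$ of the product sets $\cG\cB_j$. Hence some nonempty piece $\cG\subset(G,2G]$ satisfies
\[
|\cD|\ll|\cG|,\qquad\text{where }\cD=\cG\cB_j.
\]
Let $s_0$ be the least common multiple of $\cD$. Since $r\ll L^\eta/\log L$, each of $G$, $|\cD|$ and $s_0$ is $P^{o(1)}$.

A \emph{row} is a triple $(D,q,\bx)$ with $D\in\cD$, $q\in\cQ_1$ and $\bx=(Dqu,v')$, where $u\sim U$ and $v'\sim V$. It has weight $\alpha_u\beta'_{v'}$. A \emph{column} is a triple $(D',p,\bx')$ with $D'\in\cD$, $p\in\cQ_2$ and $\bx'=(D'pu',v)$, where $u'\sim U$ and $v\sim V$. It has weight $\alpha'_{u'}\beta_v$. The corresponding \emph{entry} is
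\begin{equation}\label{entry}
F\big(\det(\bx,\bx')/g-bq+ap\big)\quad\text{if }D=gb,\ D'=ga,\ g\in\cG,\ (a,b)\in\cR,
\end{equation}
and is $0$ otherwise. Here necessarily $g=\gcd(D,D')$. The sum of the entries, each multiplied by its two weights, is exactly $|\cG|\Sigma(F)$. There are $O(|\cG|PX)$ rows and columns.

Put $W=GBP=P^{1+o(1)}$, $Y=WU$ and $C_0=2^{K+3}$. All our vectors lie in the box $(Y,C_0Y]\times(V,2V]$, and $YV=XP^{1+o(1)}$. Their slopes $x_2/x_1$ lie in $(0,\xi)$, where $\xi=2V/Y\ge1/W$. A nonzero entry has $|\det(\bx,\bx')|\le C_0W$.

Let $Q=\lfloor YP^{-2/3}\rfloor$. Divide $[0,\infty)$ into Farey arcs $[d_1/c_1,d_2/c_2)$ of order $Q$, so that $c_1,c_2\le Q<c_1+c_2$. We identify the arcs meeting $(0,\xi)$ with elements of the set $\Gamma$ of Lemma \ref{equi}. The \emph{rows of an arc} are those whose slope lies in it. Its \emph{columns} are those whose slope is within $Q^{-2}$ of it.

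As $C_0W/Y^2\le Q^{-2}$, the rows of an arc have nonzero entries only in the columns of that arc. Every arc has length $1/(c_1c_2)\ge Q^{-2}$, so each column belongs to $O(1)$ arcs. The vector of a row or column of an arc can be written as
\begin{equation}\label{coords}
z_1(c_1,d_1)+z_2(c_2,d_2),\qquad z=(z_1,z_2)\in\ZZ^2,\quad|z_i|\le2C_0Y/c_i,
\end{equation}
and this change of coordinates preserves determinants.

\medskip
\emph{Step 2: skew arcs.}
Call an arc \emph{skew} if $\min(c_1,c_2)\le QP^{-1/10}$. We show that the entries in the rows of skew arcs have absolute sum $O(XP^{9/10+o(1)})$.

For $C\le Q/2$, the number of vectors of the box whose slope lies in an arc with $\min(c_1,c_2)\le C$ is
\begin{equation}\label{few}
\ll YVC/Q.
\end{equation}
Indeed, such an arc has an endpoint $d/c$ with $c\le C$ and $|cx_2-dx_1|\ll Y/Q$. This forces $1\le d\ll cV/Y$. For given $c$, $d$ and $cx_2-dx_1$ there are $O(Y/c)$ vectors, and \eqref{few} follows.

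Let $h=\gcd(x_1,x_2)$. Then $h$ divides $\det(\bx,\bx')$, and each value of the determinant comes from $O(h)$ vectors $\bx'$ of the box. So $O(W+h)$ vectors $\bx'$ have $|\det(\bx,\bx')|\le C_0W$. The sum of $h$ over the box is $O(YVL)$, and each vector occurs in $P^{o(1)}$ rows or columns. By \eqref{few}, the kernel $\mm$ contributes
\[
\ll P^{-1+o(1)}\big(WYVP^{-1/10}+YVL\big)\ll XP^{9/10+o(1)}.
\]

For the kernel $1_0$, fix one of the $P^{2+o(1)}$ choices of $(D,D',q,p)$. The determinant must equal $Dq-D'p$, which is coprime to $pq$ and in particular nonzero. Each $\bx$ thus has $O(W)$ partners $\bx'$. By \eqref{few}, the arcs with $\min(c_1,c_2)\le QP^{-10}$ contribute $O(YVP^{-7+o(1)})$ in all.

Next consider arcs with $c_1\sim C$, where $QP^{-10}\le C\le QP^{-1/10}$; the case $c_2\sim C$ is the same. These have $Q-2C<c_2\le Q$. By \eqref{coords} and the divisor bound, the equation $z_1z_2'-z_2z_1'=Dq-D'p$ has $O(P^{o(1)}Y^2/(CQ))$ relevant solutions. In each of them $z\not\equiv0\pmod q$ and $z'\not\equiv0\pmod p$. The conditions
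\[
q\mid c_1z_1+c_2z_2,\qquad p\mid c_1z_1'+c_2z_2'
\]
therefore confine $(c_1,c_2)$ to at most $pq$ classes modulo $pq$. By Lemma \ref{equi} they hold for $O(\xi C^2/P^2)$ arcs; the error term there is negligible, as $Q\ge x^{1/100}$. Summing over $(D,D',q,p)$ gives $O(P^{o(1)}YVC/Q)$. Summing dyadically over $C$ completes Step 2.

\medskip
\emph{Step 3: a model for the other arcs.}
Cut $(QP^{-1/10},Q]^2$ into $\lceil P\rceil^2$ equal squares. A \emph{type} consists of all $\gamma\in\Gamma$ for which $(c_1,c_2)$ lies in a given square and in a given class modulo $s_0$. Fix a nonempty type, and let $(C_1,C_2)$ be the pair $(c_1,c_2)$ of one of its members. Put $N=P^{4/5}$ and
\[
\lambda(z)=C_1z_1+C_2z_2,\qquad\cZ=\{z\in\ZZ^2\cap[-N,N]^2:Y/2\le\lambda(z)\le2C_0Y\}.
\]
For every arc of the type, the points $z$ in \eqref{coords} lie in $\cZ$. For $D\mid s_0$, the lattice $\cL_D=\{z\in\ZZ^2:D\mid\lambda(z)\}$ has index $D$, and the condition $D\mid x_1$ is equivalent to $z\in\cL_D$.

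Let $\bA$ be the matrix with rows $(D,q,z)$, where $D\in\cD$, $q\in\cQ_1$ and $z\in\cZ\cap\cL_D$. Its columns $(D',p,z')$ are defined likewise with $p\in\cQ_2$, and its entries are given by \eqref{entry} with $\det(z,z')$. No divisibility by $q$ or $p$ is imposed. There are at most $P^3$ rows and columns.

Sort the rows into classes according to $q$. For each of the $q+1$ lines $\ell$ through the origin of $\mathbb F_q^2$, list the set $\cU(q,\ell)$ of rows $(D,q,z)$ with $z\bmod q\in\ell$. Do the same for the columns. A row or column lies in exactly one listed set, so we may take $\delta=1/P$ in Lemma \ref{random}.

Each $\gamma$ of the type selects, at each prime of $\cQ_1\cup\cQ_2$, the line $c_1z_1+c_2z_2\equiv0$. Let $\bA_\gamma$ be the resulting submatrix of $\bA$. If $\gamma$ is an arc, the matrix formed by its rows and columns is a submatrix of $\bA_\gamma$.

\medskip
\emph{Step 4: the norms of the blocks.}
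For $z\in\cZ$ and fixed $c$, the symmetric convex set
\[
\cK=\{w\in[-N,N]^2:|\lambda(w)|\le2C_0Y,\ |\det(z,w)|\le cW\}
\]
has area $O(W)$, because the two linear forms have determinant $\pm\lambda(z)$. Hence $\cK$ contains $O(W/i+N)$ points of any coset of a sublattice of index $i$ in $\ZZ^2$. The term $N$ covers the case in which the points are collinear.

Write $\bA=\bA_0-\bA_1$, corresponding to $1_0$ and $\mm$. Let $\cU=\cU(q,\ell)$, and let $\cU'$ be a listed set of columns. Each has at most $P^{4/5+o(1)}$ members. A row of $\bA_1$ has at most $P^{2+o(1)}$ nonzero entries, each of size at most $P^{-1+o(1)}$. Summing the squares of the entries gives $\|\bA_1[\cU,\cdot]\|^2\le P$ and $\|\bA_1[\cU,\cU']\|\le1$.

A nonzero entry of $\bA_0$ equals $1$ and requires $\det(z,z')=Dq-D'p$. For a given column, the congruence $\det(z,z')\equiv-D'p\not\equiv0\pmod q$ determines $z\in\ell$ modulo $q$. Since $2N<q$, it determines $z$, and then the equation determines $D$. So each column of $\bA_0$ has at most one nonzero entry in $\cU$, and the same holds with rows and columns exchanged. Consequently $\|\bA_0[\cU,\cU']\|\le1$, and $\|\bA_0[\cU,\cdot]\|^2$ is at most the largest number of nonzero entries in a row.

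To bound that number, fix the row $(D,q,z)$ and a pair $(a,b)\in\cR$ with $g=D/b\in\cG$. The map $z'\mapsto\det(z,z')/g$ is a homomorphism from $\cL_{ga}$ to $\ZZ/a\ZZ$. We need it to take the value $bq$, which is a unit modulo $a$. If it does, it is onto, and the admissible $z'$ lie in one coset of a lattice of index $ga^2$ in $\ZZ^2$. There are $O(W/(ga^2)+N)=O(P/B)$ such $z'$ in $\cK$, and each determines $p$. As $|\cR|\le B^2$, a row has $O(BP)$ nonzero entries. The argument for columns is symmetric. So the hypotheses of Lemma \ref{random} hold with $\Delta\ll BP$.

\medskip
\emph{Step 5: the norm of $\bA$.}
We claim that $\|\bA\|\ll PL$. The part of $\bA$ belonging to one pair $(a,b)$ is a direct sum over $g$. It therefore suffices to bound the part belonging to fixed $g,a,b$ by $O(BPL/R)$.

Put $\varsigma(z)=z_2/(C_1\lambda(z))$, so that $\varsigma(z')-\varsigma(z)=\det(z,z')/(\lambda(z)\lambda(z'))$. Sort the points of $\cZ$ by placing $\varsigma(z)$ in intervals of length $4C_0W/Y^2$. Nonzero entries join equal or adjacent intervals only. At the cost of a factor $3$, we may thus suppose that all $z,z'$ lie in $\cL_g\cap\cK$ for a single set $\cK$ as in Step 4.

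We have $F(t)=\int_0^1(1-\psi(\vartheta))e(\vartheta t)\,d\vartheta$, where
\[
\psi(\vartheta)=\sum_{s\le R}\ \sum_{\substack{l\bmod s\\(l,s)=1}}\Big(\frac{\sin\pi H(\vartheta-l/s)}{H\sin\pi(\vartheta-l/s)}\Big)^2.
\]
The fractions $l/s$ are $R^{-2}$-separated. Hence $\psi\ll1$ everywhere, and $1-\psi(\vartheta)\ll R^{-2}$ when $\vartheta$ is within $R/(BP)$ of one of them. By Cauchy's inequality and Parseval's identity in the variables $q$ and $p$, the norm in question is at most
\[
\sup_\vartheta|1-\psi(\vartheta)|\,\|E_\vartheta\|,\qquad E_\vartheta=\big(e(\vartheta\det(z,z')/g)\big)_{z,z'\in\cL_g\cap\cK}.
\]

By Minkowski's second theorem, $\cL_g$ has a basis in which the points of $\cK$ have coordinates $|n_i|\le N_i$, where $1\le N_2\le N_1\ll N$ and $N_1N_2\ll W/g+N\ll BP$. In this basis $\det(z,z')/g=\pm(n_1n_2'-n_2n_1')$. So $E_\vartheta$ is a submatrix of the tensor product of the matrix $(e(\pm\vartheta n_1n_2))$ with its adjoint. The largest absolute row sum of the Gram matrix now gives
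\[
\|E_\vartheta\|\ll\sum_{|n|\le2N_2}\min\big(N_1,\operatorname{dist}(n\vartheta,\ZZ)^{-1}\big).
\]
Choose a reduced fraction $l/s$ with $s\le BP/R$ and $|\vartheta-l/s|\le R/(sBP)$. If $s\le R$, use $\|E_\vartheta\|\ll BP$ and $1-\psi(\vartheta)\ll R^{-2}$. If $s>R$, the usual estimate for the last sum gives $\|E_\vartheta\|\ll(BP/s+N+s)L\ll BPL/R$. This proves the claim.

\medskip
\emph{Step 6: from random lines to arcs.}
Apply Lemma \ref{random} with $n=P^3$ and $\kappa=L$. For some $\Theta\asymp B^{1/2}L$ we have $\|\widetilde\bA\|\le\Theta$, except with probability $3P^6e^{-L}$. In all cases $\|\widetilde\bA\|\le2P^3$. Let $\nu=\lceil\log P\rceil$. Since $(\log P)^2=o(L)$,
\[
\EE\operatorname{tr}(\widetilde\bA\widetilde\bA^*)^\nu\le2P^3\Theta^{2\nu}.
\]
The trace is a sum of at most $P^{6\nu}=x^{o(1)}$ terms. Each is bounded by $4^\nu$ and depends on the lines chosen at no more than $2\nu$ primes. Apply Lemma \ref{equi} with $s$ equal to $s_0$ times the product of these primes, so that $s=x^{o(1)}$. It shows that, as $\gamma$ runs over the type, these lines are jointly uniform up to a relative error $O(Q^{-1/3})$. The mean of $\operatorname{tr}(\bA_\gamma\bA_\gamma^*)^\nu$ over the type is therefore at most $3P^3\Theta^{2\nu}$. By Markov's inequality, $\|\bA_\gamma\|\le e^{10}\Theta$ for all but a proportion $3P^{-17}$ of the type.

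The types together have $O(\xi Q^2)=O(YV)$ members, and one arc contributes at most $2P^6$. So the exceptional arcs contribute $O(YVP^{-11})$ to $|\cG|\Sigma(F)$. Any other arc that is not skew contributes at most $e^{10}\Theta$ times the total number of its rows and columns. Summing over the arcs and recalling Step 2, we obtain $|\cG|\Sigma(F)\ll\Theta|\cG|PX$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{major}]
We use the method of Matom\"aki and Radziwi\l\l\ \cite{MR}. Observe that
\[
\frac1H\max\Big(0,1-\frac{|n-n'|}H\Big)=\frac1{H^2}\int1_{(y,y+H]}(n)\,1_{(y,y+H]}(n')\,dy.
\]
There are $L^{O(1)}$ choices for $a,b,s,l$ and the classes of $q,u,v$ modulo $s$. Fix them, and apply Cauchy's inequality in $y$. The integral of the square of the sum over $p,u',v'$ is $O(H^2XPL^4)$, since $\sum_{n\le4X}\tau(n)^2\ll XL^3$ and each relevant integer has $O(L)$ prime factors. With $h=H/b$, it suffices to prove for every fixed $C$ that
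\begin{equation}\label{short}
\int|S(y+h)-S(y)|^2dy\ll h^2XPL^{-C},\qquad S(y)=\sum_{q(uv-1)\le y}\alpha_u\beta_v.
\end{equation}
Here and below $q,u,v$ lie in their fixed classes.

Put $\Pi(t)=\sum_qq^{it}$, $\Psi(t)=\sum\alpha_u\beta_v(uv-1)^{it}$ and $T_0=XP/h=XL^{O(1)}$. Plancherel's theorem gives
\[
\int_0^\infty|S(ye^\sigma)-S(y)|^2\frac{dy}y=\frac1{2\pi}\int|\Pi(t)\Psi(t)|^2\frac{|e^{i\sigma t}-1|^2}{t^2}\,dt.
\]
Write $S(y+h)-S(y)=(S(y')-S(y))-(S(y')-S(y+h))$ and average over $y'\in[y+2h,y+3h]$. Only $y\asymp XP$ and $0<\sigma\ll1/T_0$ occur. Thus \eqref{short} follows from
\begin{equation}\label{dirichlet}
\int|\Pi(t)\Psi(t)|^2\min(1,T_0^2/t^2)\,dt\ll P^2X^2L^{-C}.
\end{equation}

The mean value theorem \cite[Theorem 9.1]{IK} gives $\int_{-T}^T|\Psi|^2\ll(T+X)XL^3$. This disposes of $|t|>T_1:=T_0^2L^{C+3}/X$. If $C'$ is large enough, it also disposes of those $|t|\le T_1$ with $|\Pi(t)|\le PL^{-C'}$.

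Let $\cT$ be the remaining set, and let $\nu=\lceil\log T_1/\log P\rceil\ll L^{1-2\eta}$. The coefficients of $\Pi^\nu$ have square sum at most $\nu!P^\nu$. By the discrete mean value theorem \cite[Theorem 9.4]{IK}, a $1$-separated subset of $\cT$ has $O(L(2\nu L^{2C'})^\nu)=x^{o(1)}$ points.

For $|t|\le T_1$, apply Mellin inversion to $(1-1/n)^{it}$ times a smooth cutoff to $n\asymp X$. Since $T_1/X=L^{O(1)}$, we get
\[
|\Psi(t)|^2\ll L^{O(1)}\int\Big|\sum_u\alpha_uu^{i(t+w)}\Big|^2\Big|\sum_v\beta_vv^{i(t+w)}\Big|^2\frac{dw}{1+w^2}.
\]
Integrate over $t\in\cT$. The range $|w|>X$ gives $O(Xx^{o(1)})$ trivially. For $|w|\le X$, Lemma \ref{known}(c) saves an arbitrary power of $L$ in the sum over $u$, and Lemma \ref{known}(d) bounds the integral of the other factor by $O(V^2L)$. This proves \eqref{dirichlet}.
\end{proof}

\section{Primes of the form $am+1$}

From now on $\cB=\cB_K$, $B=B_K$, and $\cQ$ is any set of at least $P/L$ primes in $(P,2P]$. Let $q\in\cQ$ and $b\in\cB$ be independent and uniformly distributed.

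\begin{lem}\label{typeII}
Assume \eqref{UV}. Let $\alpha$ be the restriction of $\mu$ to a subinterval of $(U,2U]$, let $\beta$ be supported on $(V,2V]$ with $|\beta_v|\le1$, and put $f=\alpha*\beta$. Then
\[
\sum_{m\ge1}|\EE f(qbm+1)|^2\ll\frac X{PB}\,L^5B^{-1/4}.
\]
\end{lem}

\begin{proof}
Expand the square, with a second pair $(p,a)\in\cQ\times\cB$. The probability that $p=q$, or that $a$ and $b$ share more than $K/2$ primes, is $O(L/P+r^{-K/2})=O(B^{-1/4})$. For each such choice, the sum over $m$ is $O(XL^3/(PB))$ by Cauchy's inequality and Lemma \ref{known}(a).

Partitioning $\cQ$ at random shows that the sum over $p\ne q$ is four times an average of sums over $q\in\cQ_1$ and $p\in\cQ_2$, with $\cQ_1,\cQ_2$ disjoint. Fix $h=\gcd(a,b)\in\cB_i$, where $i\le K/2$, and write $a=ha_1$, $b=hb_1$. The numbers $h$, $a_1p$ and $b_1q$ are pairwise coprime. So a pair $n,n'>1$ has the form $(qbm+1,pam+1)$ if and only if
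\[
b_1q(n'-1)=a_1p(n-1)\quad\text{and}\quad n\equiv1\pmod h.
\]
Detect the congruence with characters modulo $h$. After renaming the variables, the terms with this $h$ form an average of sums $\Sigma(1_0)$ with $j=K-i$. By Propositions \ref{minor} and \ref{major}, these are $O(XPB_{K-i}^{1/2}L)$. There are at most $B_i$ values of $h$, and $B_iB_{K-i}^{1/2}\le B^{3/4}$. Dividing by $(|\cQ||\cB|)^2\ge P^2B^2L^{-4}$ finishes the proof.
\end{proof}

The exponent $5$ does not depend on $K$, so the lemma saves any desired power of $L$ when $K$ is large.

\begin{prop}\label{primes}
Fix $A\ge1$, put $Z=L^{10A+50}$, and let $K$ be sufficiently large in terms of $\eta$ and $A$. Let $c\sim Z$ be a uniformly distributed integer independent of $q$ and $b$, and put
\[
a=2qbc.
\]
If $x^{1/10}\le M\le x^2$, then all but $O(ML^{-A})$ integers $m\sim M$ satisfy
\[
\PP(am+1\text{ is prime})\ge\frac1{3L}.
\]
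\end{prop}

\begin{proof}
Let $\cE$ be the set of exceptions. Since $am+1\le x^3$, and proper prime powers are negligible,
\begin{equation}\label{upper}
\sum_{m\in\cE}\EE\Lambda(am+1)\le|\cE|+O(M^{2/3}).
\end{equation}
Let $y=M^{1/10}$. For $n>y$, Vaughan's identity reads
\[
\Lambda(n)=\sum_{\substack{d\mid n\\d\le y}}\mu(d)\log\frac nd-\sum_{\substack{dl\mid n\\d,l\le y}}\mu(d)\Lambda(l)+\sum_{\substack{uv=n\\u,v>y}}\mu(u)\sum_{\substack{l\mid v\\l>y}}\Lambda(l).
\]
Insert this in \eqref{upper}. The last term splits into $O(L)$ dyadic pieces with $UV\asymp MPBZ$, and its inner sum is $O(L)$. For each $c$, apply Cauchy's inequality and then Lemma \ref{typeII}, with $2cm$ in the role of $m$. The total is $O(ML^{9/2}Z^{1/2}B^{-1/8})$, which is $O(ML^{-A})$ for large $K$.

In the first two terms fix $q$ and $b$, and write $N=am$. We may replace $\log(N+1)$ by $\log c+\log(2qbm)$ at a total cost $O(y)$. Each modulus $s\le y^2$ now carries coefficients of size $O(L)$. The sequences $1$ and $\log c$ on $c\sim Z$ have $D_\beta(s)\ll L$ for all $s$, so Lemma \ref{known}(e) applies to the variables $m$ and $c$ with $\Delta\ll(L/Z)^{1/9}\le L^{-A-5}$. It allows us to replace $1_{s\mid N+1}$ by $1_{(s,N)=1}/\phi(s)$, with a total error $O(ML^{-A})$. (Both expressions vanish if $(s,2qb)>1$.) The first two terms become
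\begin{equation}\label{mainterm}
\sum_{d\le y}g_1(d)\log\frac Nd-\sum_{\substack{l\le y\\(l,N)=1}}\frac{\Lambda(l)}{\phi(l)}\sum_{d\le y}g_l(d),\qquad g_l(d)=\frac{\mu(d)\phi(l)}{\phi(dl)}1_{(d,N)=1}.
\end{equation}

Write the multiplicative function $g_l$ as the convolution of $\mu(n)/n$ with $h_l(n)$. Then $h_l(p^i)=(g_l(p)+1/p)p^{1-i}$. This equals $p^{-i}$ if $p\mid N$, and is $O(p^{-i-1})$ otherwise. As $N\le x^3$, we have $\sum_n|h_l(n)|n^{1/\log L}\ll L$, so the terms $n>\sqrt y$ are negligible. The Prime Number Theorem now gives, for every fixed $C$,
\[
\sum_{d\le y}g_l(d)\ll L^{-C},\qquad-\sum_{d\le y}g_1(d)\log d=\sum_nh_1(n)+O(L^{-C}).
\]
Since $N$ is even,
\[
\sum_nh_1(n)=\prod_{p\mid N}\frac p{p-1}\prod_{p\nmid N}\Big(1-\frac1{(p-1)^2}\Big)>1.32.
\]
Hence \eqref{mainterm} exceeds $1.3$, and the left side of \eqref{upper} is at least $1.3|\cE|-O(ML^{-A})$. It follows that $|\cE|\ll ML^{-A}$.
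\end{proof}

\section{The lower bound for $V(x+h)-V(x)$}

We first thin out the multipliers $a$ until they all divide one small number.

\begin{lem}\label{dzero}
Fix $A\ge1$ and $\eps>0$. For large $x$ there is an integer $d_0\le\exp\{L^\eps/4\}$ with the following property. The set $\cE$ of those $m\in(x^{1/10},x]$ for which no $a\mid d_0$ makes $am+1$ prime satisfies $\sum_{m\in\cE}1/m\le L^{-A}$.
\end{lem}

\begin{proof}
Take $\eta=\min(\eps/5,1/10)$ and $P=\exp\{L^{2\eta}\}$, and let $\cQ$ consist of all the primes in $(P,2P]$. We use Proposition \ref{primes} with $A+2$ in place of $A$, taking $K$ so large that $|\cB|\ge L$. For given $q$ and $c$, put
\[
T(m;q,c)=3L\,\PP_b(2qbcm+1\text{ is prime}).
\]
Fix an integer $\nu\ge2$. The probability that $\nu$ independent copies of $b$ take exactly $j$ values is $O(L^{j-\nu})$. So Lemma \ref{known}(b) gives $\sum_{m\sim M}T^\nu\ll M(\log L)^\nu$ for $x^{1/10}\le M\le x$. If $\nu$ is large, this yields
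\[
\sum_{m\sim M}\EE_{q,c}\,T1_{T>L^\eta}\ll ML^{-A-2}.
\]
Combined with Proposition \ref{primes}, it shows that all but $O(ML^{-A-2})$ integers $m\sim M$ have $\EE_{q,c}\,T1_{T\le L^\eta}\ge1/2$. For these $m$ we have $\PP_{q,c}(T>0)\ge L^{-\eta}/2$.

Draw $\lceil L^{2\eta}\rceil$ independent pairs $(q_i,c_i)$, and put $d_0=2\prod_{p\in\cS}p\prod_iq_ic_i$. Then $\log d_0\ll L^{4\eta}$. Each $m$ just described lies in $\cE$ with probability at most $\exp\{-L^\eta/2\}$. The expected value of $\sum_{m\in\cE}1/m$ is therefore $O(L^{-A-1})$, and some draw has the required property.
\end{proof}

With this $d_0$, set $d=d_0^3\phi(d_0)$. Thus $d\le\exp\{L^\eps\}$.

\begin{lem}\label{totient}
Let $1\le j\le3$. Suppose $m_1,\dots,m_j$ lie in $(x^{1/10},x]\setminus\cE$, and $m_i>d_0m_{i+1}$ for $i<j$. Then $dm_1\cdots m_j$ is a totient.
\end{lem}

\begin{proof}
Choose primes $p_i=a_im_i+1$ with $a_i\mid d_0$. They are distinct and exceed $d_0$. Put $t=d_0^3/(a_1\cdots a_j)$. Then
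\[
\phi(d_0t\,p_1\cdots p_j)=t\phi(d_0)\prod_{i\le j}a_im_i=dm_1\cdots m_j.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{multiples}]
We may assume $A\ge1$. If $dm\le x$ is not a totient, then $m\le x^{1/10}$ or $m\in\cE$. There are at most $x^{1/10}+(x/d)L^{-A}$ such $m$, and $d=x^{o(1)}$ by its construction.
\end{proof}

Friedlander and Lagarias \cite{FL} used algebraic identities to find integers without large prime factors in intervals shorter than $x^{1/2}$. We need the expected order of magnitude for the number of factorizations, which calls for exponential sums. The subdivision in the next proof is the one used by Ivi\'c \cite{Iv} for large values in the divisor problem.

\begin{lem}\label{triples}
Fix $0<\delta\le1/1000$. For large $y$, put
\[
h=y^{17/41+2\delta},\quad M_1=y^{17/41+\delta},\quad M_2=y^{17/41},\quad M_3=y^{7/41-\delta}.
\]
There are $\gg h$ triples of positive integers with $m_2\sim M_2$, $m_3\sim M_3$ and $y<m_1m_2m_3\le y+h$.
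\end{lem}

\begin{proof}
Let $w$ be a nonzero smooth function supported in $(0,1)$, with $0\le w\le1$. Write $m=m_2$ and $l=m_3$, and give each triple the weight $w(m/M_2-1)\,w((m_1ml-y)/h)$. By Poisson summation in $m_1$, the total weight is
\[
\sum_{l\sim M_3}\sum_mw\Big(\frac m{M_2}-1\Big)\frac h{lm}\sum_{k\in\ZZ}\widehat w\Big(\frac{kh}{lm}\Big)e\Big(-\frac{ky}{lm}\Big).
\]
The term $k=0$ is $\gg h$. Since $M_2M_3/h=y^{7/41-3\delta}$, the terms $|k|>y^{7/41-2\delta}$ are negligible. By conjugation, it suffices to show that the terms $k\sim K_0$ contribute $O(hy^{-\delta})$ whenever $1/2\le K_0\le y^{7/41-2\delta}$.

Put $F=K_0M_1$, which is the size of the phase, and $J=F/M_2=K_0y^\delta$. Apply Poisson summation in $m$, followed by stationary phase. The sum over $m$ becomes
\[
\frac h{M_2M_3}\Big(\frac{M_2}{\sqrt F}\sum_{j\asymp J}g\Big(\frac k{K_0},\frac l{M_3},\frac jJ\Big)e\big(-2\sqrt{jky/l}\big)+O(1)\Big),
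\]
where $g$ is smooth and its derivatives are bounded independently of $y$. The error is acceptable. Separate the variables in $g$ by Fourier inversion, and put $n=jk$ and $N=K_0^2y^\delta$. It remains to prove
\begin{equation}\label{expsum}
S:=\sum_{n\asymp N}a_n\sum_{l\sim M_3}b_l\,e\big(2\sqrt{ny/l}\big)\ll M_3F^{1/2}y^{-\delta}
\end{equation}
whenever $|a_n|\le\tau(n)$ and $|b_l|\le1$.

Cut the range of $l$ into intervals of length $R_0=y^{4/41}$. Cauchy's inequality, over $n$ and over these intervals, gives
\[
|S|^2\ll N(\log y)^3\frac{M_3}{R_0}\sum_{|l-l'|\le R_0}\Big|\sum_{n\asymp N}e\big(2\sqrt{ny}\,(l^{-1/2}-l'^{-1/2})\big)\Big|.
\]
For $l\ne l'$ the phase has size $F'=F|l-l'|/M_3\ge N$. The exponent pair $(2/7,4/7)$ \cite[Ch.~3]{GK} bounds the inner sum by $O((F'/N)^{2/7}N^{4/7})$. Hence
\[
\frac{|S|^2}{M_3^2F(\log y)^3}\ll\frac{N^2}{R_0F}+\Big(\frac{N^9R_0^2}{F^5M_3^2}\Big)^{1/7}
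=K_0^3y^{-21/41+\delta}+\big(K_0^{13}y^{-91/41+6\delta}\big)^{1/7}.
\]
The right side is at most $y^{-5\delta}+y^{-20\delta/7}$, which proves \eqref{expsum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gaps}]
Assume $\eps<1$, and choose $\delta\le1/1000$ with $17/41+3\delta<\theta$. Apply Lemma \ref{dzero} with $A=2$ and with $\eps/2$ in place of $\eps$. Apply Lemma \ref{triples} with $y=x/d$, and write $h_0=y^{17/41+2\delta}$.

Each triple has $m_1>d_0m_2$ and $m_2>d_0m_3$, and its members lie in $(x^{1/10},2M_1]$. Since $h_0/M_1=y^\delta$, Lemma \ref{known}(a) shows that the number of triples with a member in $\cE$ is at most
\[
3\sum_{\substack{m\in\cE\\m\le2M_1}}\ \sum_{y/m<n\le(y+h_0)/m}\tau(n)\ll h_0L\sum_{m\in\cE}\frac1m\ll\frac{h_0}L.
\]
So $\gg h_0$ triples remain. The sum of $\tau_3(n)^2$ over $(y,y+h_0]$ is $O(h_0L^8)$, so by Cauchy's inequality these triples have $\gg h_0L^{-8}$ distinct products. By Lemma \ref{totient}, a proportion $\gg1/(dL^8)$ of the integers in $(x,x+dh_0]$ are totients.

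This holds for every large starting point $x$, and $dh_0=o(x^\theta)$. Filling at least half of $(x,x+h]$ with consecutive intervals of this kind gives the theorem.
\end{proof}

\section{The lower bound for $V^{(k)}(x)$}

Luca and Pomerance \cite[Theorem 1]{LP} proved that for large $x$,
\[
V^{(k)}(x)\le\frac x{L^k}\exp\big\{13k^{3/2}(\log L\,\log\log L)^{1/2}\big\}.
\]
Only the lower bound in Theorem \ref{iterates} is therefore at issue. We obtain it from chains of primes. Let $a_1,a_2,\dots$ be independent copies of the multiplier $a$ of Proposition \ref{primes}. Given $m$, define
\begin{equation}\label{chain}
n_0=m,\qquad n_i=a_in_{i-1}+1\quad(i\ge1).
\end{equation}

\begin{lem}\label{chains}
Fix $k$, and take $A$ in Proposition \ref{primes} large enough in terms of $k$. If $x^{1/2}\le M\le x$, then all but $O(ML^{-2})$ integers $m\sim M$ satisfy $\PP(n_1,\dots,n_k\text{ are prime})\ge(4L)^{-k}$.
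\end{lem}

\begin{proof}
Let $\cE_i$ be the set of $m$ for which the inequality fails with $i$ in place of $k$. Put $A_1=A$ and $A_{i+1}=A_i/2-11$. We show by induction that $\cE_i$ has $O(ML^{-A_i})$ members $m\sim M$ when $x^{1/2}\le M\le x^{1+1/i}$ and $i\le k$. Proposition \ref{primes} gives the case $i=1$.

If $m\in\cE_{i+1}$ is not an exception in that proposition, then $\PP(am+1\in\cE_i)\ge1/(12L)$. On the other hand, Cauchy's inequality gives
\[
\sum_{m\sim M}\PP(am+1\in\cE_i)\ll\frac{L^2}{PBZ}\sum_{\substack{n\in\cE_i\\n\asymp MPBZ}}\tau_4(n-1)\ll ML^{10-A_i/2}.
\]
This completes the induction.
\end{proof}

To prevent many chains from giving the same value, we use multipliers whose iterated totients have few prime factors. Let $\Phi$ be the completely multiplicative function with $\Phi(p)=p(p-1)$, and let $\Phi_j$ be its $j$th iterate. Put $w_j(n)=\Omega(\Phi_j(n))$, so that $w_0=\Omega$. Each $w_j$ is completely additive, and $w_j\le w_{j+1}$. Since $\phi(n)\mid\Phi(n)$ and $w_{j+1}(p)=w_j(p)+w_j(p-1)$, we have
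\begin{equation}\label{w}
w_j(\phi(n))\le w_{j+1}(n),\qquad w_{j+1}(p)\le1+(j+1)w_j(p-1).
\end{equation}

\begin{lem}\label{tame}
Fix $j\ge0$ and $\gamma,C>0$. The sum of $1/n$ over $n\le t$ with $w_j(n)>(\log t)^\gamma$ is $O((\log t)^{-C})$.
\end{lem}

\begin{proof}
For $j=0$, use $\sum_{n\le t}(3/2)^{\Omega(n)}/n\ll(\log t)^{3/2}$. In general,
\[
w_{j+1}(n)\le w_j(n)\big(1+\max_{p\mid n}w_j(p-1)\big).
\]
So if $w_{j+1}(n)>(\log t)^\gamma$, then either $w_j(n)$ or some $w_j(p-1)$ with $p\mid n$ exceeds $(\log t)^{\gamma/3}$. The multiples of $p$ up to $t$ have reciprocal sum $O((\log t)/(p-1))$, and the lemma follows by induction.
\end{proof}

Lemma \ref{tame} controls the small factors $b$ and $c$ of a multiplier. The prime $q$ is too large for this, and we choose its range $\cQ$ by induction. Let $\mathrm T(j)$ be the following assertion: \emph{there is a constant $\kappa$ such that, for all large $t$, at least $t/(\log t)^\kappa$ primes $q\le t$ satisfy $w_j(q)\le\kappa(\log\log t)^{1/3}$.} Clearly $\mathrm T(0)$ is true.

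\begin{lem}\label{many}
Assume $\mathrm T(j)$, and fix $k\ge1$ and $\eps>0$. For large $x$ there are at least $xL^{-k-1-\eps}$ chains \eqref{chain} of primes $n_0,\dots,n_k$ with
\[
x^{2/3}<n_0<n_k\le x,\qquad\omega(n_0-1)\le(\log L)^2,\qquad w_j(a_i)\ll(\log L)^{1/3}\quad(1\le i\le k).
\]
\end{lem}

\begin{proof}
Choose $\eta$ with $2\eta\kappa k<\min(1,\eps)$, and apply $\mathrm T(j)$ with $t=\exp\{2L^{2\eta}\}$. For some $P$ satisfying \eqref{P}, the interval $(P,2P]$ contains $\gg PL^{-2\eta\kappa}$ of the primes it provides. Let these form $\cQ$, and put $M=x/(2^{K+5}PBZ)^k$. Then $n_k\le x$ whenever $m\sim M$.

There are $\gg M/L$ primes $m\sim M$ which are not exceptions in Lemma \ref{chains} and which have $\omega(m-1)\le(\log L)^2$. The expected number of them for which $n_1,\dots,n_k$ are all prime is $\gg ML^{-k-1}$. For any given $a_1,\dots,a_k$, that number is $O(M(\log L)^{k+1}L^{-k-1})$ by Lemma \ref{known}(b).

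Apply Lemma \ref{tame} to $c$ and to the primes of $\cS$. It shows that $w_j(a_i)\ll(\log L)^{1/3}$ for all $i$, except with probability $O((\log L)^{-k-2})$. The exceptional tuples may therefore be discarded. Each remaining tuple has probability
\[
\ll\prod_{i\le k}\frac{\tau_3(a_i)}{|\cQ||\cB|Z}\le(PBZ)^{-k}L^{2\eta\kappa k+o(1)}.
\]
The number of chains is thus at least $M(PBZ)^kL^{-k-1-2\eta\kappa k-o(1)}$, which suffices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iterates}]
We first show that $\mathrm T(j)$ implies $\mathrm T(j+1)$. Take $k=j+1$ and $\eps=1$ in Lemma \ref{many}. The prime $n_k$ determines its chain, because $n_{i-1}$ is the largest prime factor of $n_i-1$. Also $w_0(n_0)=1$, and \eqref{w} gives
\[
w_i(n_i)\le1+i\big(w_{i-1}(a_i)+w_{i-1}(n_{i-1})\big)\qquad(1\le i\le j+1).
\]
Hence $w_{j+1}(n_{j+1})\ll(\log L)^{1/3}$, and $\mathrm T(j+1)$ follows. So $\mathrm T(j)$ holds for every $j$.

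The lower bound for $V^{(1)}(x)$ comes from the numbers $p-1$. We prove the bound for $V^{(k+1)}(x)$, where $k\ge1$. Take the chains of Lemma \ref{many} with $j=k$, and define $s_k=a_k$ and $s_i=a_i\phi(s_{i+1})$ for $1\le i<k$. Since $s_i\le n_k/n_0<x^{1/3}$, the prime $n_{i-1}$ does not divide $s_i$. By induction $\phi_{k-i+1}(n_k)=s_in_{i-1}$, and so
\[
v:=\phi_{k+1}(n_k)=\phi(s_1)(n_0-1)\le x.
\]
By \eqref{w}, $w_i(s_i)\le w_k(a_i)+w_{i+1}(s_{i+1})$ for $i<k$. Therefore all the numbers $\Omega(s_i)$ and $\Omega(\phi(s_i))$ are at most some $w\ll(\log L)^{1/3}$.

Now fix $v$, and count the chains that produce it. We have $\omega(v)\ll(\log L)^2$. So there are at most $(\omega(v)+1)^w=L^{o(1)}$ choices for $\phi(s_1)$, and each determines $n_0$. Every prime $p\mid s_i$ satisfies $p-1\mid\phi(s_i)$, so a given $\phi(s_i)$ allows at most $(2^w+1)^w=L^{o(1)}$ values of $s_i$. A given $s_i$ allows at most $2^w$ values of $a_i$, and for $i<k$ each of these determines $\phi(s_{i+1})$. Thus $v$ arises from $L^{o(1)}$ chains, and
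\[
V^{(k+1)}(x)\ge xL^{-k-1-\eps-o(1)}.
\]
Since $\eps>0$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
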